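\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsfonts, mathrsfs}

\newcommand{\oR}{{\mathbb R}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\fR}{{\mathfrak R}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fC}{{\mathfrak C}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}

\begin{document}

\begin{center}
{\Large\bf Wedge algebras of quantum fields with\\[2mm]
noncommutative time are not hyperfinite}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In local quantum field theory, under standard phase-space
assumptions, the von Neumann algebra of a wedge is always the same
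hyperfinite factor. Noncommutativity of time is shown to destroy
this universality. For an arbitrary theory that is not purely
chiral, in any dimension $d\ge2$, the wedge algebra obtained by
Moyal deformation (warped convolution) with $\theta^{01}>0$ is not
hyperfinite, whereas a purely spatial deformation preserves
hyperfiniteness. The main theorem is a rigidity property of the
deformed vacuum: finitely many correlations between two opposite
wedges suffice to certify that the total energy is small. If there
is a mass gap, the $C^*$-algebra generated by the two wedge
algebras contains all compact operators, and the wedge algebra is
a full factor. As a consequence, the deformed massive and massless
free fields have nonisomorphic wedge algebras. The modular-twisted
product used to describe gravitational scrambling is also shown to
be nonhyperfinite at every positive coupling.
\end{abstract}

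\noindent MSC classes: 81T05, 81T75, 46L36, 46L60, 46L65

\section{Introduction and motivation}

The starting point of this paper is Soloviev's study~\cite{S11} of
the Moyal product on the Gel'fand-Shilov spaces, which was
motivated by the problem of causality in quantum field theory on a
space-time with $[x^\mu,x^\nu]=i\theta^{\mu\nu}$~\cite{DFR}. Any
quantum field can be deformed by replacing the tensor product of
its test functions with the Moyal tensor product
\begin{equation}
(u_1\otimes_\theta\dots\otimes_\theta u_n)^\sim(k_1,\dots,k_n)
=\prod_j\tilde u_j(k_j)\prod_{j<l}e^{-\frac i2k_j\theta k_l},
\qquad \tilde u(k)=\int u(x)e^{ikx}dx,
\label{1.1}
\end{equation}
whose restriction to the diagonal is the star product. Each term
of its expansion in $\theta$ preserves supports, but the product
itself does not, and microcausality fails~\cite{Green,S08}. One
response, developed in~\cite{S07,S11}, is to formulate a weaker
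causality condition with analytic test functions. Another was
found by Grosse and Lechner~\cite{GL1,GL2}, who observed that
fields deformed with $\theta$ and $-\theta$ commute exactly when
they are placed in suitable opposite wedges. Buchholz, Lechner,
and Summers~\cite{BS,BLS} turned this observation into a general
construction, called warped convolution. It assigns to the wedge
algebra $\cR$ of any theory a deformed algebra $\cR_\theta$, whose
commutant is the deformed algebra of the opposite wedge.

Commutativity is only the weakest form of causal independence. In
local theories with the split property, the wedge algebra is also
hyperfinite, i.e., its degrees of freedom can be exhausted by
finite subsystems. It is then isomorphic to one and the same
factor of type III$_1$, whatever the dimension, the masses, and
the interaction~\cite{BDF,Haa}. We ask whether this structure
survives on noncommutative space-time. The known results suggest
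that it might. The deformation changes neither the type of the
wedge algebra nor its modular objects~\cite{BLS}, and Rieffel's
deformation~\cite{R}, on which it is based, preserves nuclearity
of $C^*$-algebras~\cite{Kas}. Nonhyperfinite examples have come
instead from free probability~\cite{DLR,LTU}, where ordinary
particle statistics is given up from the outset. The closest
earlier work is that of Lechner and Scotford~\cite{LS}. Using
limits of large boosts, they proved for the deformed free field in
two dimensions that a lightlike translate of $\cR_\theta$ has
trivial relative commutant in $\cR_\theta$. This does not decide
whether $\cR_\theta$ is hyperfinite, and we know of no published
answer even for the free field.

We answer the question for all theories at once, excluding only
those whose energy-momentum spectrum lies on a single light ray.
{\it If $\theta^{01}>0$, then $\cR_\theta$ is never hyperfinite.}
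Moreover, for every $\delta>0$, there are finitely many
$A_j\in\cR_\theta$ and $B_j\in\cR_\theta'$ such that
\begin{equation}
\sum_jA_jB_j\ \ge\ E(H>\delta)\qquad\text{and}\qquad
\sum_j\langle\Omega,A_jB_j\Omega\rangle<\delta,
\label{1.2}
\end{equation}
where $\Omega$ is the vacuum and $E(H>\delta)$ is a spectral
projection of the total energy. Thus a state that nearly
reproduces finitely many vacuum correlations across the edge of
the wedge has small energy with high probability. This resembles
the Gauss law of gravity, and it is false in every massive theory
with hyperfinite wedge algebras.

The idea of the proof is as follows. Hyperfiniteness would allow
one to cut the system along the edge without disturbing the wedge.
Any such cut leaves a sharp mark on each of the two horizons and
so fixes both light-cone coordinates of the edge, although these
coordinates do not commute. This picture is in the spirit
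of~\cite{DFR}. To make it into a proof, we use the noncommutative
F.~and M.~Riesz theorem, which goes back to Forelli~\cite{F} and
Arveson~\cite{A}. The derivation of~\eqref{1.2} also borrows from
Akemann and Ostrand~\cite{AO} the idea of decoupling an algebra
from its commutant at infinity.

Sec.~2 fixes the assumptions and recalls the properties of warped
convolutions. In Sec.~3, we study the states obtained by
retracting the algebra of a null half-space onto the wedge
algebra, and we show that in all these states the identity can be
approximated by operators with one-sided momentum transfer. In
Sec.~4, we prove that the Moyal product carries two such
operators, boosted in opposite directions, into the wedge. This
rules out states that are retracted along both horizons. In
Sec.~5, we deduce the criterion for hyperfiniteness and apply it
to the split property and to the scrambling algebra of Penington
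and Tabor~\cite{PT}. Sec.~6 contains the proof of~\eqref{1.2}. In
Sec.~7, we show that $\cR_\theta$ is a full factor in massive
theories and is not full in the usual scale-invariant ones. Sec.~8
lists some consequences and open questions. A lemma on commutators
at high momentum is proved in the Appendix.

\section{Wedge algebras and their Moyal deformation}

Let $d\ge2$ and let $px$ denote the Minkowski product with
signature $(+,-,\dots,-)$. We set
$$
W=\{x\in\oR^d\colon x^1>|x^0|\},\qquad n_\pm=(\pm1,1,0,\dots,0),
\qquad p_\pm=p^0\mp p^1 .
$$
Then $pn_\pm=\pm p_\pm$, and $W$ consists of the points
$sn_++s'n_-+x_\perp$, where $s,s'>0$ and $x_\perp$ lies in the
edge $x^0=x^1=0$. A theory is described by a triple
$(\cR,U,\Omega)$ on a separable Hilbert space $\cH$, subject to
the following conditions.
\begin{itemize}
\item[(i)] $U(x)=e^{iPx}$ is a strongly continuous unitary
representation of $\oR^d$ with spectrum in the closed forward cone
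$\overline V_+$, and its invariant vectors are the multiples of
the unit vector $\Omega$.
\item[(ii)] $\cR$ is a von Neumann algebra for which $\Omega$ is
cyclic and separating, and $\alpha_x(\cR)\subset\cR$ for
$x\in\overline W$, where $\alpha_x=\Ad U(x)$.
\item[(iii)] Neither $P_+$ nor $P_-$ is the zero operator.
\end{itemize}
These conditions are assumed throughout. If (iii) fails, the
spectrum lies on a light ray and the deformation defined below is
trivial. We write $E$ for the spectral measure of $P$, and we put
$H=P^0$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$. States
are not assumed to be normal unless this is stated.

Conditions (i) and (ii) imply that $\cR$ is a factor of type
III$_1$ (see~\cite{L} and Lemma~2.1 of~\cite{BL}). Let $\Delta$
and $J$ be the modular objects of $(\cR,\Omega)$, and let
$\sigma_t=\Ad\Delta^{-it/2\pi}$. By Borchers' theorem~\cite{Bor},
$\sigma_t$ acts on the translations as a boost:
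\begin{equation}
\sigma_t(U(sn_\pm))=U(e^{\pm t}sn_\pm),\qquad
\sigma_t(U(x_\perp))=U(x_\perp).
\label{2.1}
\end{equation}
The continuity of $U$ gives
\begin{equation}
\bigcap_{r>0}\alpha_{-rx}(\cR)=\cR,\qquad x\in\overline W.
\label{2.2}
\end{equation}
By Connes' theorem~\cite{C76}, a factor on $\cH$ is hyperfinite if
and only if it is injective, i.e., is the range of a conditional
expectation defined on $B(\cH)$.

An operator $A\in B(\cH)$ is called smooth if $\alpha_x(A)$ is
infinitely differentiable in norm. The smooth operators form a
Fr\'echet algebra $\cC^\infty$ with the norms
$\|A\|_N=\max_{|\gamma|\le N}\|\partial_x^\gamma\alpha_x(A)\|$. It
contains $\alpha_u(A)=\int u(x)\alpha_x(A)dx$ for every bounded
$A$ and every $u$ in the Schwartz space $S$. For a von Neumann
algebra $\cM$, we put $\cM^\infty=\cM\cap\cC^\infty$.

Let $\theta$ be a real antisymmetric matrix and let
$(Qp)^\mu=-\frac12\theta^{\mu\nu}p_\nu$. The warped convolution of
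$A\in\cC^\infty$ is
\begin{equation}
A_\theta=\int\alpha_{Qp}(A)\,dE(p).
\label{2.3}
\end{equation}
On a vector $\Psi$ of bounded energy, this means that
$A_\theta\Psi=\int F(y)U(y)\Psi\,dy$, where
$\int F(y)e^{ipy}dy=\chi(p)\alpha_{Qp}(A)$ and
$\chi\in C_0^\infty$ equals 1 near the spectral support of $\Psi$.
We let $\cM_\theta$ denote the von Neumann algebra generated by
the $A_\theta$ with $A\in\cM^\infty$. We call $\theta$ admissible
if
$$
\vartheta:=\theta^{01}\ge0\qquad\text{and}\qquad
\theta^{0j}=\theta^{1j}=0\quad\text{for $j\ge2$}.
$$
The remaining entries are arbitrary, and the sign of $\vartheta$
only determines which of two opposite wedges is called $W$. For
admissible $\theta$,
\begin{equation}
Qp=\tfrac{\vartheta}{4}\,(p_-n_++p_+n_-)+
(\text{a vector in the edge}).
\label{2.4}
\end{equation}
Hence $Q\overline V_+\subset\overline W$. Furthermore, $Q$
commutes with the boosts, and so
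$\sigma_t(A_\theta)=\sigma_t(A)_\theta$. We use the following
results from Secs.~2 and~3 of~\cite{BLS}.

\medskip
{\bf Theorem~1\,}(Buchholz, Lechner, Summers): {\it The map
$A\to A_\theta$ is a continuous linear map of $\cC^\infty$ into
itself. It commutes with translations and with taking adjoints,
and it satisfies $1_\theta=1$ and
$(A_\theta)_{\theta'}=A_{\theta+\theta'}$. For $A_j\in B(\cH)$ and
$u_j\in S$,
\begin{equation}
\alpha_{u_1}(A_1)_\theta\cdots\alpha_{u_n}(A_n)_\theta=
\Bigl(\int(u_1\otimes_\theta\dots\otimes_\theta u_n)(x_1,\dots,x_n)\,
\alpha_{x_1}(A_1)\cdots\alpha_{x_n}(A_n)\,dx\Bigr)_\theta .
\label{2.5}
\end{equation}
If $\theta$ is admissible, then $\cR_\theta$ satisfies {\rm(ii)},
has the same modular objects as $\cR$, and its commutant is
$\cR_\theta'=(\cR')_{-\theta}$.}
\medskip

Formula~\eqref{2.5} is the homomorphism property with respect to
Rieffel's product, written out for smeared operators. If
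$\theta^{01}=-\theta^{10}$ are the only nonzero entries, then only
translations in the $(x^0,x^1)$-plane enter~\eqref{2.3},
and~\eqref{2.5} also holds for smearing over this plane.

Theorem~1 shows that $\cR_\theta$ is a factor
satisfying~\eqref{2.2}. It also gives, for admissible $\theta$ and
$\theta'$,
\begin{equation}
(\cR_\theta)_{\theta'}=\cR_{\theta+\theta'}.
\label{2.6}
\end{equation}
Indeed, the left-hand side contains the right-hand side, and the
same is true of their commutants $((\cR')_{-\theta})_{-\theta'}$
and $(\cR')_{-\theta-\theta'}$.

\section{Retractions of the half-space algebras}

From now on, $\theta$ is admissible. Let $\fR$ be the unital
$*$-algebra generated by the operators $\alpha_u(A)_\theta$ with
$A\in\cR$ and $u\in C_0^\infty(W)$. It is contained in
$\cR_\theta^\infty$ and is mapped into itself by all $\sigma_t$
and by the $\alpha_x$ with $x\in\overline W$. Letting $u$ tend to
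the $\delta$-function, we see that $\fR$ is weakly dense in
$\cR_\theta$. Sliding the wedge along one of its horizons, we
obtain the algebras of two null half-spaces,
$$
\fB_\pm=\text{the norm closure of }\
\bigcup_{s>0}\alpha_{-sn_\pm}(\fR).
$$
The $C^*$-algebra $\fB_\pm$ is invariant under $\sigma_t$ and
under the group $\alpha_{sn_\pm}$, $s\in\oR$, whose orbits in
$\fB_\pm$ are norm continuous.

By a retraction of $\fB_\pm$ we mean a unital completely positive
map $\Phi\colon\fB_\pm\to\cR_\theta$ that is the identity on
$\fR$. Let $K_\pm$ be the set of states $\omega\circ\Phi$, where
$\Phi$ ranges over the retractions of $\fB_\pm$. The retractions
form a convex set which is compact in the topology of pointwise
weak convergence and is invariant under
$\Phi\to\sigma_{-t}\Phi\sigma_t$. Therefore $K_\pm$ is convex,
weak-$*$ compact, and boost invariant. Our first lemma says that a
state in $K_\pm$ is orthogonal to its translates along the
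horizon, however small the translation.

\medskip
{\bf Lemma~1:} {\it Let $\rho\in K_\pm$, $s>0$, and $\delta>0$.
There is $c\in\fB_\pm$ such that $0\le c\le1$,
$\rho(1-c)<\delta$, and $\rho(\alpha_{sn_\pm}(c))<\delta$.

Proof.} We take the upper sign; the other case differs by the
replacement $t\to-t$. Put $\cN=\cR_\theta$ and
$\cM=\alpha_{-sn_+}(\cN)$. We first check the known fact
(cf.~\cite{LS}) that there is no normal conditional expectation
$F\colon\cM\to\cN$. Suppose that $F$ exists. By~\eqref{2.1}
and~\eqref{2.2}, the algebras
$\sigma_{-t}(\cM)=\alpha_{-e^{-t}sn_+}(\cN)$ decrease to $\cN$ as
$t\to+\infty$. For $X\in\cM$ and $t>0$, let
$X_t=\sigma_tF\sigma_{-t}(X)\in\cN$. For every $Y\in\cN$,
$$
\omega(YX_t)-\omega(YX)=(\omega\circ F-\omega)(\sigma_{-t}(YX))\to0
\qquad(t\to+\infty),
$$
because the normal functional $\omega\circ F-\omega$ vanishes on
$\cN$, which contains all weak cluster points of
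$\sigma_{-t}(YX)$. Hence a weak cluster point $X_\infty\in\cN$ of
$X_t$ satisfies $X_\infty\Omega=X\Omega$. Since $\Omega$ separates
$\cM$, we have $X=X_\infty$, and thus $\cM=\cN$. Then $U(sn_+)$
commutes with $\Delta$, and~\eqref{2.1} gives $P_+=0$, contrary
to~(iii).

Now let $\rho=\omega\circ\Phi$ and let $\fD$ be the norm closure
of $\alpha_{-sn_+}(\fR)$. The restriction of $\Phi$ to $\fD$ and
the inclusion of $\fD$ in $\cM$ have normal extensions
$\bar\Phi\colon\fD^{**}\to\cN$ and $\iota\colon\fD^{**}\to\cM$.
Let $z$ be the central projection of $\fD^{**}$ that supports
$\iota$, so that $\iota$ maps $z\fD^{**}$ isomorphically onto
$\cM$. The algebra $\fR$ lies in the multiplicative domain of
$\Phi$, hence $\bar\Phi$ is an $\fR$-bimodule map. It follows that
$\bar\Phi(z)$ commutes with $\fR$. Since $\cN$ is a factor,
$\bar\Phi(z)=\lambda1$ for some $\lambda\ge0$. If $\lambda>0$,
then $\iota(X)\to\lambda^{-1}\bar\Phi(zX)$ is a normal unital
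completely positive map $\cM\to\cN$ which fixes $\fR$, and
therefore $\cN$. This has just been excluded.

So $\bar\Phi(z)=0$, while $\iota(z)=1$. Approximating $1-z$ by
Kaplansky's density theorem, we find $c\in\fD$ with $0\le c\le1$,
$\rho(1-c)<\delta$, and $\omega(c)<\delta$. Finally,
$\alpha_{sn_+}(c)$ belongs to the norm closure of $\fR$, where
$\rho=\omega$, and hence $\rho(\alpha_{sn_+}(c))=\omega(c)$. The
lemma is proved.
\medskip

Let $I$ be one of the open half-lines $\oR_+$, $\oR_-$. We let
$\fB_\pm(I)$ denote the linear span of the operators
\begin{equation}
\int w(s)\,\alpha_{sn_\pm}(c)\,ds,\qquad c\in\fB_\pm,\quad
\tilde w\in C_0^\infty(I),
\label{3.1}
\end{equation}
where $\tilde w(\kappa)=\int w(s)e^{i\kappa s}ds$. Taking adjoints
interchanges $\fB_\pm(\oR_+)$ and $\fB_\pm(\oR_-)$.

\medskip
{\bf Lemma~2:} {\it For either half-line $I$ and for every
$\delta>0$, there is $b\in\fB_\pm(I)$ such that
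$\rho((1-b)^*(1-b))<\delta$ for all $\rho\in K_\pm$.

Proof.} We write $\beta_s=\alpha_{sn_\pm}$. The noncommutative
F.~and M.~Riesz theorem says that if a bounded linear functional
$\mu$ on $\fB_\pm$ vanishes on $\fB_\pm(I)$, then
\begin{equation}
\|\mu\circ\beta_s-\mu\|\to0\qquad(s\to0).
\label{3.2}
\end{equation}
For completeness, we derive it from the theorem of Haagerup and
Pisier~\cite{HP} that the dual of a $C^*$-algebra has the analytic
Radon-Nikodym property. This means that every bounded holomorphic
function on a disk or half-plane with values in this dual has
nontangential limits in norm almost everywhere. By the assumption
on $\mu$, the bounded functions $s\to\mu(\beta_s(c))$ all have
spectrum in the same closed half-line. Their Poisson integrals
thus define a bounded holomorphic $\fB_\pm^*$-valued function
$\mu_\zeta$ on the upper or lower half-plane, and
$\mu_{s+iy}=\mu_{iy}\circ\beta_s$. The norm limit as $y\to0$
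exists for some $s$, hence for $s=0$, where it must equal $\mu$.
Each $\mu_{iy}$ has property~\eqref{3.2}, and so does their norm
limit.

Fix $\rho\in K_\pm$, and let $\pi$ and $\Psi$ be its GNS
representation and cyclic vector. Let $\Xi$ be the component of
$\Psi$ orthogonal to $\pi(\fB_\pm(I))\Psi$, and put
$\mu(c)=\langle\Xi,\pi(c)\Psi\rangle$. This functional
satisfies~\eqref{3.2}, and $|\mu(c)|^2\le\rho(c)$ whenever
$0\le c\le1$. For such $c$,
$$
\|\Xi\|^2=\mu(1)\le\rho(1-c)^{1/2}+\|\mu-\mu\circ\beta_s\|+
\rho(\beta_s(c))^{1/2}.
$$
Choosing first $s$ small and then $c$ by Lemma~1, we conclude that
$\Xi=0$. In other words, the function
$f(b,\rho)=\rho((1-b)^*(1-b))$ has infimum zero over
$b\in\fB_\pm(I)$ for each $\rho$. It is convex in $b$ and is
continuous and affine in $\rho$, which ranges over a compact
convex set. By the minimax theorem~\cite{Fan},
$\inf_b\max_\rho f=\max_\rho\inf_bf=0$, which completes the proof.

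\section{Moyal products of oppositely boosted operators}

The results of Sec.~3 hold in the undeformed theory as well. The
next lemma is where noncommutativity of time enters.

\medskip
{\bf Lemma~3:} {\it Let $\vartheta>0$, $a\in\fB_+(\oR_-)$, and
$b\in\fB_-(\oR_-)$. Then the norm distance from
$\sigma_{-t}(a)\sigma_t(b)$ to $\cR_\theta^\infty$ tends to zero
as $t\to+\infty$.

Proof.} The product is bilinear and the $\sigma_t$ are isometric.
We may therefore assume that $a$ and $b$ have the
form~\eqref{3.1}, and we may replace them with arbitrarily good
norm approximations.

Let $\se$ be the antisymmetric matrix whose only nonzero entries
are $\se^{01}=-\se^{10}=1$. For $0<\varepsilon<\vartheta$, the
matrix $\theta'=\theta-\varepsilon\se$ is admissible.
By~\eqref{2.5}, every $c\in\fR$ can be written as
$T(\theta)_\theta$, where $T(\theta)$ is a linear combination of 1
and of integrals of the kind appearing there. We keep the $A_j$
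and $u_j$ fixed and vary the matrix. The kernel~\eqref{1.1} is a
continuous $S$-valued function of the matrix, so
$T(\theta')\to T(\theta)$ in $\cC^\infty$ as $\varepsilon\to0$.
The operator $X=T(\theta')_{\theta'}$ belongs to
$\cR_{\theta'}^\infty$ by~\eqref{2.5}, and
$$
X_{\varepsilon\se}=T(\theta')_\theta\to c\quad\text{in norm as
$\varepsilon\to0$}.
$$
A translation of $c$ along $n_\pm$ in~\eqref{3.1} can be absorbed
into $w$, and averaging $c$ over small positive translations along
$n_\mp$ changes it little in norm. Writing
$\alpha_{s,s'}=\alpha_{sn_++s'n_-}$, we see that it suffices to
consider
$$
a=\iint w_1(s)v(s')\,\alpha_{s,s'}(X_{\varepsilon\se})\,ds\,ds',\qquad
b=\iint v(r)w_2(r')\,\alpha_{r,r'}(Y_{\varepsilon\se})\,dr\,dr'.
$$
Here $\varepsilon$ is fixed, $X,Y\in\cR_{\theta'}^\infty$,
$v\in C_0^\infty(\oR_+)$, and $\tilde w_1,\tilde w_2$ are
supported in $-L$, where $L$ is a compact interval in $\oR_+$.

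For the matrix $\varepsilon\se$, the phase factor in~\eqref{1.1}
for a pair of momenta $k$, $l$ is
$$
\exp\Bigl\{-\frac{i\varepsilon}{4}\bigl[(kn_+)(ln_-)-(kn_-)(ln_+)\bigr]\Bigr\}.
$$
Using~\eqref{2.1} and~\eqref{2.5}, we obtain
$\sigma_{-t}(a)\sigma_t(b)=Z(t)_{\varepsilon\se}$, where
\begin{equation}
Z(t)=\int G_1(s,r')\,G_2(s',r)\;
\sigma_{-t}(\alpha_{s,s'}(X))\,\sigma_t(\alpha_{r,r'}(Y))\,
ds\,ds'dr\,dr'
\label{4.1}
\end{equation}
and, with $\Theta=\varepsilon e^{2t}/4$ and
$\eta=\varepsilon e^{-2t}/4$,
$$
\tilde G_1(\kappa,\lambda)=\tilde w_1(\kappa)\tilde w_2(\lambda)
e^{-i\Theta\kappa\lambda},\qquad
\tilde G_2(\kappa,\lambda)=\tilde v(\kappa)\tilde v(\lambda)
e^{i\eta\kappa\lambda}.
$$
We claim that both kernels are concentrated in the positive
quadrant for large $t$.

For $G_2$, we expand $e^{i\eta\kappa\lambda}$ by Taylor's formula.
The first $M$ terms give a function supported in
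$\supp v\times\supp v$, and the remainder is $O(\eta^M)$ in $S$.
Hence $\|G_2\|_{L^1}=O(1)$, and the integral of $|G_2|$ outside
$\oR_+^2$ is $O(\eta^M)$ for every $M$.

For $G_1$, we have the two representations
$$
G_1(s,r')=\frac1{2\pi}\int w_1(s+\Theta\lambda)\tilde w_2(\lambda)
e^{-i\lambda r'}d\lambda=
\frac1{2\pi}\int\tilde w_1(\kappa)w_2(r'+\Theta\kappa)
e^{-i\kappa s}d\kappa .
$$
Taking the geometric mean of the resulting bounds, we find that
for every $M$,
$$
|G_1(s,r')|\le C_M\,(1+\dist(s,\Theta L))^{-M}
(1+\dist(r',\Theta L))^{-M}.
$$
Hence $\|G_1\|_{L^1}=O(\Theta^2)$, and the integral of $|G_1|$
outside $\oR_+^2$ decreases faster than any power of $\Theta$.

Let $Z_0(t)$ be the part of integral~\eqref{4.1} over the region
$s,s',r,r'>0$. In this region the integrand belongs to
$\cR_{\theta'}$, and so $Z_0(t)\in\cR_{\theta'}^\infty$.
By~\eqref{2.6}, $Z_0(t)_{\varepsilon\se}\in\cR_\theta^\infty$. The
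norm $\|\cdot\|_N$ of the operator product in~\eqref{4.1} is
$O(e^{Nt})$ uniformly in $s,s',r,r'$, while the integral of
$|G_1G_2|$ outside the region is $O(e^{-Mt})$ for every $M$. Thus
$Z(t)-Z_0(t)\to0$ in $\cC^\infty$. By Theorem~1,
$\|Z(t)_{\varepsilon\se}-Z_0(t)_{\varepsilon\se}\|\to0$, and the
lemma is proved.

\medskip
{\bf Theorem~2:} {\it If $\vartheta>0$, there is no state $\rho$
on $B(\cH)$ that coincides with $\omega$ on $\cR_\theta^\infty$
and whose restrictions to $\fB_+$ and $\fB_-$ belong to $K_+$ and
$K_-$, respectively.

Proof.} Suppose that $\rho$ is such a state, with GNS
representation $\pi$ and cyclic vector $\Psi$. We choose
$a^*\in\fB_+(\oR_+)$ and $b\in\fB_-(\oR_-)$ by Lemma~2 with
$\delta=1/16$, and we put $a_t=\sigma_{-t}(a)$,
$b_t=\sigma_t(b)$. Since $K_+$ and $K_-$ are boost invariant,
$$
\|\pi(a_t^*)\Psi-\Psi\|<\tfrac14,\qquad
\|\pi(b_t)\Psi-\Psi\|<\tfrac14
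$$
for all $t$. Consequently $|\rho(a_tb_t)-1|\le9/16$.

On the other hand, Lemma~3 shows that
$\rho(a_tb_t)-\omega(a_tb_t)\to0$ as $t\to+\infty$, and
$\omega(a_tb_t)=\langle a^*\Omega,\sigma_{2t}(b)\Omega\rangle$.
By~\eqref{3.1} and~\eqref{2.1}, $\sigma_{2t}(b)\Omega$ is a finite
sum of vectors $\tilde w(-e^{-2t}P_-)\sigma_{2t}(c)\Omega$. Since
$\tilde w(0)=0$, the operators $\tilde w(-e^{-2t}P_-)^*$ tend
strongly to zero. Hence $\omega(a_tb_t)\to0$ and
$\rho(a_tb_t)\to0$, a contradiction.

\section{When is the deformed algebra hyperfinite?}

{\bf Theorem~3:} {\it The factor $\cR_\theta$ is hyperfinite if
and only if $\theta^{01}=0$ and $\cR$ is hyperfinite.

Proof.} Let $\vartheta>0$. If $\Phi$ were a conditional
expectation of $B(\cH)$ onto $\cR_\theta$, then its restrictions
to $\fB_\pm$ would be retractions, and the state $\omega\circ\Phi$
would contradict Theorem~2.

The case $\vartheta=0$ follows from the familiar fact~\cite{Kas}
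that Rieffel deformation does not change the crossed product. In
this case,~\eqref{2.3} involves only the group $\Gamma$ of
translations along the edge, which acts by automorphisms on $\cR$
and on $\cR_\theta$. Let $\lambda$ be its regular representation,
with spectral measure $E_\lambda$. We realize $\cR\rtimes\Gamma$
on $\cH\otimes L^2(\Gamma)$ as the algebra generated by
$\cR\otimes1$ and $U\otimes\lambda$, and similarly for
$\cR_\theta$. The unitary $V=\int U(Qk)\otimes dE_\lambda(k)$
commutes with $U\otimes\lambda$. For $A\in\cR^\infty$, the
operator $V(A_\theta\otimes1)V^*$ is the warped convolution of
$A\otimes1$ with respect to $U\otimes\lambda$, and so it belongs
to $\cR\rtimes\Gamma$. Thus
$V(\cR_\theta\rtimes\Gamma)V^*\subset\cR\rtimes\Gamma$. The matrix
$-\theta$ is now admissible too, and the same argument together
with~\eqref{2.6} gives the opposite inclusion. Crossed products by
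abelian groups preserve injectivity, and the converse holds by
Takesaki duality~\cite{T}. The theorem is proved.
\medskip

In particular, the split property, which expresses the statistical
independence of separated regions, fails at short distances even
in a much weakened form.

\medskip
{\it Corollary~1: Let $\vartheta>0$ and $e_1=(0,1,0,\dots,0)$.
There is $r_0>0$ such that for $0<r<r_0$, no injective von Neumann
algebra, and in particular no type I factor, lies between
$\cR_\theta$ and $\alpha_{-re_1}(\cR_\theta)$.

Proof.} Otherwise we have conditional expectations of $B(\cH)$
onto such algebras for a sequence $r\to0$. A pointwise weak
cluster point of them fixes $\cR_\theta$ and, by~\eqref{2.2},
takes values in $\cR_\theta$, contrary to Theorem~3.
\medskip

The next application concerns the algebras constructed by Dybalski
and Tanimoto~\cite{DT,Tan} for massless waves in two dimensions.
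They reappear in~\cite{PT}, under the name of modular-twisted
products, as the algebras of gravitational scrambling. Let
$\mathcal A_1$ and $\mathcal A_2$ be von Neumann algebras on
separable Hilbert spaces, with cyclic and separating unit vectors
$\Omega_1$ and $\Omega_2$. Let $P_j\ge0$ be nonzero self-adjoint
operators with kernels ${\mathbb C}\Omega_j$, such that
$\Ad e^{isP_1}$ maps $\mathcal A_1$ into itself and
$\Ad e^{-isP_2}$ maps $\mathcal A_2$ into itself for $s\ge0$.

\medskip
{\it Corollary~2: For every $g>0$, the von Neumann algebra
generated by $\mathcal A_1\otimes1$ and
$e^{-igP_1\otimes P_2}(1\otimes\mathcal A_2)e^{igP_1\otimes P_2}$
is a nonhyperfinite factor.

Proof.} The algebra $\cR=\mathcal A_1\bar\otimes\mathcal A_2$,
with $P_+=P_1\otimes1$ and $P_-=1\otimes P_2$, satisfies
(i)--(iii) for $d=2$. Let $\vartheta=2g$ and
$V=e^{igP_1\otimes P_2/2}$. By~\eqref{2.3} and~\eqref{2.4},
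$$
(A_1\otimes1)_\theta=V(A_1\otimes1)V^*,\qquad
(1\otimes A_2)_\theta=V^*(1\otimes A_2)V
$$
for smooth $A_j\in\mathcal A_j$. The product of these operators
takes $\Omega_1\otimes\Omega_2$ to
$V(A_1\Omega_1\otimes A_2\Omega_2)$. They therefore generate a
subalgebra of $\cR_\theta$ which is invariant under the modular
group and has the vacuum as a cyclic vector. By Takesaki's
theorem~\cite{T}, it equals $\cR_\theta$. Hence the algebra in
question is $V^*\cR_\theta V$, and Theorem~3 applies.

\section{The total energy and the correlations across the edge}

To obtain~\eqref{1.2}, we show that a state of infinite energy
with vacuum correlations across the edge supplies retractions by
itself. The reason is that at large momentum the deformation moves
the two wedges far apart.

\medskip
{\bf Lemma~4:} {\it Let $\vartheta>0$ and $s>0$. If
$A\in\alpha_{-sn_\pm}(\cR)$ and $B\in\cR'$ are smooth, then}
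\begin{equation}
[A_\theta,B_{-\theta}]\,E(P_\mp\ge4s/\vartheta)=0.
\label{6.1}
\end{equation}

The proof is given in the Appendix. Let $\fC_0$ be the linear span
of the products $AB$, where $A\in\cR_\theta$ and $B\in\cR_\theta'$
are smooth, and let $\fC$ be its norm closure. Since $\cR_\theta$
is a factor, the $C^*$-algebra $\fC$ is irreducible, and $\omega$
is a pure state on it.

\medskip
{\bf Theorem~5's} proof in the next section will use only the
second assertion of the following theorem, which is our main
result.

\medskip
{\bf Theorem~4:} {\it Let $\vartheta>0$ and $\delta>0$. Every
state $\rho$ on $B(\cH)$ that coincides with $\omega$ on $\fC_0$
satisfies $\rho(E(H>\delta))=0$. There is a self-adjoint
$X\in\fC_0$ such that $X\ge E(H>\delta)$ and $\omega(X)<\delta$.

Proof.} Let $\mathscr S$ be the set of states on $B(\cH)$ that
coincide with $\omega$ on $\fC$. Take $\rho\in\mathscr S$, with
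GNS representation $\pi$ on $\cK$ and cyclic vector $\Psi$. We
define two commuting projections
$$
z_\pm=\sup_{\Lambda>0}\pi(E(P_\pm\le\Lambda)).
$$
If $T$ is smooth, then $P_\pm TE(P_\pm\le\Lambda)$ is bounded, and
so $\|E(P_\pm>\Lambda')TE(P_\pm\le\Lambda)\|\to0$ as
$\Lambda'\to\infty$. The same holds for $T^*$. Hence $z_\pm$
commute with $\pi(\cC^\infty)$, and in particular with $\pi(\fC)$,
$\pi(\fB_+)$, and $\pi(\fB_-)$. We claim that $z_+z_-\Psi=\Psi$.

Suppose that $z\Psi\ne0$, where $z$ is one of the projections
$(1-z_+)(1-z_-)$, $z_+(1-z_-)$, $(1-z_+)z_-$. Let
$\Xi=z\Psi/\|z\Psi\|$ and
$\rho'=\langle\Xi,\pi(\cdot)\Xi\rangle$. On $\fC$, the state
$\rho'$ is dominated by a multiple of the pure state $\omega$, and
so it equals $\omega$. Therefore the formula $VT\Omega=\pi(T)\Xi$,
$T\in\fC$, defines an isometry $V\colon\cH\to z\cK$ with
$VT=\pi(T)V$ for $T\in\fC$. The unital completely positive map
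$\Phi=V^*\pi(\cdot)V$ is a $\fC$-bimodule map, and
$\rho'=\omega\circ\Phi$.

If $z\le1-z_-$, then Lemma~4 shows that on the invariant subspace
$z\cK$, the generators of $\pi(\fB_+)$ commute with
$\pi(B_{-\theta})$ for all smooth $B\in\cR'$. Then so does the
whole of $\pi(\fB_+)$, and $\Phi(\fB_+)$ commutes with all such
$B_{-\theta}$. By Theorem~1, $\Phi(\fB_+)\subset\cR_\theta$. Thus
$\Phi$ is a retraction of $\fB_+$, and $\rho'|_{\fB_+}\in K_+$.
Similarly, $z\le1-z_+$ implies $\rho'|_{\fB_-}\in K_-$.

The case $z=(1-z_+)(1-z_-)$ is now excluded by Theorem~2. If
$z=z_+(1-z_-)$, then $\Xi\in z_+\cK$, and hence
$\pi(U(sn_+))\Xi\to\Xi$ as $s\to0$. It follows that
$\|\rho'\circ\alpha_{sn_+}-\rho'\|\to0$, whereas Lemma~1 shows
that this norm is at least 1 for every $s>0$. The third case is
symmetric, and the claim is proved.

We have shown that the continuous functions
$\rho\to\rho(E(P_\pm>\Lambda))$ on the weak-$*$ compact set
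$\mathscr S$ decrease pointwise to zero as $\Lambda\to\infty$. By
Dini's theorem, their suprema tend to zero. But $\mathscr S$ is
boost invariant, so by~\eqref{2.1} these suprema do not depend on
$\Lambda>0$. They are therefore zero. Since $H=(P_++P_-)/2$, the
first assertion follows.

For the second, consider the sublinear functional
$$
q(T)=\inf\{\omega(X)\colon X=X^*\in\fC_0,\ X\ge T\}
$$
on the bounded self-adjoint operators. By the Hahn-Banach theorem,
there is a real linear functional $\rho\le q$ that agrees with $q$
at $E(H>\delta)$. We have $q(T)\le0$ for $T\le0$, and
$q(\pm X)=\pm\omega(X)$ for self-adjoint $X\in\fC_0$. Hence $\rho$
defines a state in $\mathscr S$. It follows that
$q(E(H>\delta))=0$, which completes the proof.

\section{A special role of the mass gap}

A bounded sequence $T_k$ in a factor is called centralizing if
$\|[T_k,\varphi]\|\to0$ for every normal functional $\varphi$. In
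our standard representation, this is equivalent to
$T_k-JT_k^*J\to0$ in the strong-$*$ topology. The factor is
full~\cite{C74} if every such sequence is asymptotically scalar. A
hyperfinite factor of type III is never full.

\medskip
{\bf Theorem~5:} {\it Let $\vartheta>0$, and suppose that the
spectrum of $H$ lies in $\{0\}\cup[m,\infty)$ with $m>0$. Then
$\fC$ contains all compact operators, and $\cR_\theta$ is a full
factor. If a sequence of states on $B(\cH)$ converges to a normal
state on all products $AB$ with $A\in\cR_\theta$ and
$B\in\cR_\theta'$, then it converges in norm.

Proof.} Let $\Pi$ be the projection onto $\Omega$. Theorem~4 with
$\delta<\min(m,1)$ gives $X\in\fC$ such that $X\ge1-\Pi$ and
$\omega(X)<1$. The spectral subspace of $X$ for $(-\infty,1)$ is
nonzero and contains no nonzero vector orthogonal to $\Omega$, so
it is one-dimensional. Thus $X$ has an isolated simple eigenvalue,
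and $\fC$ contains a projection of rank one. Being irreducible, it
contains all compact operators.

A centralizing sequence $T_k$ in $\cR_\theta$ satisfies
$[T_k,A]\to0$ strongly for $A\in\cR_\theta$, and it commutes with
$\cR_\theta'$. Hence $[T_k,Y]\to0$ strongly for all $Y\in\fC$.
Taking $Y=\Pi$, we get $T_k\Omega-\omega(T_k)\Omega\to0$, and
likewise for $T_k^*$. Since $\Omega$ is separating,
$T_k-\omega(T_k)1\to0$ in the strong-$*$ topology.

Finally, states that converge on the products $AB$ converge on
$\fC$, and so on the operators of finite rank. If the limit is
normal, it is nearly supported by a projection of finite rank, and
norm convergence follows from the Cauchy-Schwarz inequality. The
theorem is proved.

\medskip
{\it Remark:} This proof also shows that~\eqref{1.2} cannot hold
for all $\delta$ in a massive theory whose wedge algebra is
hyperfinite.
\medskip

The mass gap cannot be omitted, because the deformation does not
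affect sequences of vanishing energy.

\medskip
{\bf Theorem~6:} {\it Suppose that $\cR$ is hyperfinite and that
$\Omega$ is cyclic for the union of the algebras
$\cR\cap\alpha_x(\cR)'$, $x\in W$. Suppose also that there are
unitaries $D(\lambda)$, $\lambda>0$, which fix $\Omega$, normalize
$\cR$, and satisfy $D(\lambda)U(x)D(\lambda)^*=U(\lambda x)$. Then
$\cR_\theta$ is not full.

Proof.} The hyperfinite factor of type III$_1$ is isomorphic to
its tensor product with the hyperfinite factor of type
II$_1$~\cite{Haa,T}. Hence $\cR$ contains self-adjoint unitaries
$T_k$ with
\begin{equation}
\|T_k\Omega-JT_k\Omega\|\to0,\qquad\omega(T_k)\to0,\qquad
\|T_k\Omega\|\to1.
\label{7.1}
\end{equation}
We average $T_k$ with a smooth probability density compactly
supported in $W$, sufficiently close to the origin to
preserve~\eqref{7.1}. The result is a smooth self-adjoint
contraction in $\alpha_{x_k}(\cR)$ for some $x_k\in W$.
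Conjugation by $D(\lambda_k)$ also preserves~\eqref{7.1}, because
$D(\lambda_k)$ commutes with $J$. Taking $\lambda_k$ large enough,
we may thus assume that the $T_k$ are self-adjoint contractions in
$\alpha_{ke_1}(\cR)$ which satisfy~\eqref{7.1}, and that every
derivative of positive order of $\alpha_x(T_k)$ tends to zero in
norm.

If $A\in\cR\cap\alpha_x(\cR)'$ and $k$ is large, then
$(T_k-JT_kJ)A\Omega=A(T_k\Omega-JT_k\Omega)$. Hence
$T_k-JT_kJ\to0$ strongly. The self-adjoint operators
$(T_k)_\theta$ are uniformly bounded by Theorem~1. The functions
$\alpha_{Qp}(T_k)-T_k$ tend to zero with all derivatives, locally
uniformly in $p$, and so~\eqref{2.3} gives $(T_k)_\theta-T_k\to0$
strongly. Since $\cR_\theta$ has the same modular conjugation as
$\cR$, the sequence $(T_k)_\theta$ is centralizing in
$\cR_\theta$. By~\eqref{7.1}, it is not asymptotically scalar,
which completes the proof.
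\medskip

The massless free scalar field in four dimensions satisfies the
assumptions of Theorem~6, and the massive one satisfies those of
Theorem~5. Their undeformed wedge algebras are isomorphic. For
$\theta^{01}>0$, their deformed wedge algebras are isomorphic
neither to each other nor to the undeformed one.

\section{Concluding remarks}

We have used only the spectrum condition, uniqueness of the
vacuum, and wedge localization. The results therefore apply to
deformations of interacting theories as well as free ones, and to
arbitrarily small $\theta^{01}>0$. The mechanism is
nonperturbative. The kernel $G_1$ in Lemma~3 is displaced by a
distance of order $\Theta$, which is not reproduced by any partial
sum of the Moyal series.

Summers and Werner~\cite{SW} showed that Bell's inequality for a
standard pair $(\cM,\cM')$ is maximally violated in every normal
state if and only if $\cM$ absorbs the hyperfinite factor of type
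II$_1$ tensorially. This is the case for the usual wedge algebras,
but not for a full factor. By Theorem~5, this property of local
theories is also lost in every massive theory deformed with
$\theta^{01}>0$.

Our results concern warped convolutions, and we make no claim
about models defined perturbatively by star-product Lagrangians.
The proof of Theorem~4 relies on compactness and gives no bound on
the number or the norms of the operators in~\eqref{1.2}. It would
be useful to find such operators explicitly for the free field. We
also leave open whether the full factors of Theorem~5 depend, up
to isomorphism, on the dimension or on the product
$m^2\theta^{01}$.

\section*{Appendix: Proof of Lemma~4}

We follow the computation by which wedge locality is obtained
in~\cite{BS}, keeping track of the spectral supports. Let $\Psi_1$
and $\Psi_2$ be vectors of bounded energy, and let $\Sigma$ be the
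product of their spectral supports. For a compactly supported,
norm smooth function $G\colon\oR^{2d}\to B(\cH)$, we write
$G(q,q')=\iint e^{-iqx+iq'y}\hat G(x,y)\,dx\,dy$ and define
$$
\mathcal I(G)=\iint\langle U(x)\Psi_1,\hat G(x,y)U(y)\Psi_2\rangle\,dx\,dy .
$$
Only the compression of $G$ to a spectral subspace of bounded
energy matters here, and on this subspace $U$ is norm smooth. We
need two properties:
\begin{itemize}
\item[(a)] $\mathcal I(G)=0$ if $\supp G$ does not meet $\Sigma$;
\item[(b)] $\mathcal I(G)$ does not change when $G(q,q')$ is
replaced with $\alpha_{Q(q-q')}(G(q,q'))$.
\end{itemize}
Choose a scalar $g_0\in C_0^\infty$ equal to 1 on $\supp G$ and,
in case (a), vanishing near $\Sigma$. Multiplying the Fourier
representation of $G$ by $g_0$, we reduce both statements to the
case $G=g(q,q')T$, with a scalar function $g$ and a constant
operator $T$. All expressions involved are ultraweakly continuous
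in $T$, so we may take $T=|\xi\rangle\langle\xi'|$. Then
$$
\mathcal I(G)=\iint g(q,q')\,\langle\Psi_1,dE(q)\xi\rangle\,
\langle\xi',dE(q')\Psi_2\rangle,
$$
which proves (a). The replacement in (b) multiplies the last
integrand by $e^{i(q-q')Q(q-q')}$, and this factor equals 1 by
antisymmetry. By (a), $\mathcal I$ extends to all smooth $G$ by
means of a cutoff equal to 1 near $\Sigma$.

Definition~\eqref{2.3} gives
\begin{align*}
\langle\Psi_1,A_\theta B_{-\theta}\Psi_2\rangle&=
\langle(A^*)_\theta\Psi_1,B_{-\theta}\Psi_2\rangle=
\mathcal I\bigl(\alpha_{Qq}(A)\,\alpha_{-Qq'}(B)\bigr),\\
\langle\Psi_1,B_{-\theta}A_\theta\Psi_2\rangle&=
\mathcal I\bigl(\alpha_{-Qq}(B)\,\alpha_{Qq'}(A)\bigr)=
\mathcal I\bigl(\alpha_{-Qq'}(B)\,\alpha_{Qq}(A)\bigr),
\end{align*}
where the last equality is (b). Therefore
$$
\langle\Psi_1,[A_\theta,B_{-\theta}]\Psi_2\rangle=
\mathcal I\bigl(\alpha_{-Qq'}([\alpha_{Q(q+q')}(A),B])\bigr).
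\eqno{({\rm A}1)}
$$
Let $\Psi_2$ lie in the range of $E(P_\mp\ge4s/\vartheta)$.
By~\eqref{2.4} and the spectrum condition,
$Q(q+q')-sn_\pm\in\overline W$ for all $(q,q')\in\Sigma$. If we
replace $A$ with $\alpha_y(A)$, where $y\in W$, then
$\alpha_{Q(q+q')}(\alpha_y(A))\in\cR$ for $(q,q')$ in a
neighborhood of $\Sigma$. The commutator on the right-hand side
of (A1) then vanishes in this neighborhood, and the matrix element
is zero by (a). Letting $y\to0$ and using the density of the
vectors of bounded energy, we obtain~\eqref{6.1}.

\end{document}
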